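\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,hyperref}

\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SF}{\omega_{\rm SF}}
\newcommand{\OV}{\omega_{\rm OV}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\begin{document}

\title[Instanton corrections on elliptic K3 surfaces]{Instanton corrections to the collapsing \\ Ricci-flat metrics on elliptic K3 surfaces}
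\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gross and Wilson showed that the Ricci-flat metrics on an elliptic K3 surface with small nodal fibers are exponentially close to being semi-flat. We determine the difference to all exponential orders. As predicted by Gaiotto-Moore-Neitzke, it is computed by a Riemann-Hilbert problem whose coefficients count tropical discs.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

Let $f:M\to N=\PP^1$ be an elliptic K3 surface whose singular fibers are $24$ nodal curves. We do not assume that $M$ is projective or that $f$ has a section. Let $N^\circ$ be the set of regular values, $M^\circ=f^{-1}(N^\circ)$, and let $F$ be the fiber class. Fix a holomorphic symplectic form $\Omega$ and a class $\kappa\in H^{1,1}(M,\R)$ with $\kappa\cdot F=4\pi^2$. For all large $R$, Yau's theorem \cite{Ya} gives a unique K\"ahler form $\omega=\omega_R$ with class in $\kappa+\R F$ such that
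\begin{equation}\label{ma}
\omega^2=\tfrac12R^2\,\Omega\wedge\bar\Omega.
\end{equation}
The Ricci-flat metrics $R^{-2}\omega_R$ collapse to $N$ as $R\to\infty$. To any solution of \eqref{ma} we attach the twistor family of holomorphic symplectic forms
$$\varpi[\omega]=-\tfrac{iR}{2}(\zeta^{-1}\Omega+\zeta\bar\Omega)-\omega\qquad(\zeta\in\C^*).$$

The class $\kappa$ singles out local angle coordinates $\theta_1,\theta_2\in\R/2\pi\Z$ on the smooth fibers (Section \ref{ss:sf}). There are local holomorphic functions $Z_1,Z_2$ on $N^\circ$, with $dZ_2=\tau\,dZ_1$ and $\Im\tau>0$, such that $\Omega=dZ_1\wedge d\theta_2-dZ_2\wedge d\theta_1$. The \emph{semi-flat} solution of \eqref{ma} is
$$\SF=d\theta_1\wedge d\theta_2+\tfrac12R^2\Im\tau\; i\,dZ_1\wedge d\bar Z_1.$$
A \emph{charge} is a pair $\gamma=(\theta_\gamma,Z_\gamma)=n_1(\theta_1,Z_1)+n_2(\theta_2,Z_2)+{\rm const}$ with $n_1,n_2\in\Z$. Charges form a local system on $N^\circ$, with pairing $\langle\gamma,\gamma'\rangle=n_1n_2'-n_2n_1'$. We call $|Z_\gamma(u)|$ the \emph{mass} and $\arg Z_\gamma(u)$ the \emph{phase} of $\gamma$ at $u$. Put
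$$\xi_\gamma=-\tfrac R2(\zeta^{-1}Z_\gamma+\zeta\bar Z_\gamma)+i\theta_\gamma,\qquad X_\gamma=e^{\xi_\gamma},$$
and write $\xi_j$ for $\gamma=(\theta_j,Z_j)$. Then $\varpi[\SF]=d\xi_1\wedge d\xi_2$.

Near each critical value there is a charge $e$, unique up to sign, which belongs to the vanishing cycle. Starting from the values $a_{ke}=(-1)^{k-1}/k^2$, the Kontsevich-Soibelman wall-crossing formula produces rational numbers $a_\gamma(u)$ for all $u\in N^\circ$ (Proposition \ref{bps}). They are weighted counts of tropical discs and do not depend on $R$. At a given $u$, only finitely many of them are nonzero below any given mass.

Fix $u\in N^\circ$ and $\Lambda>0$. Let $h_\phi=\sum a_\gamma(u)X_\gamma$, summed over the charges of phase $\phi$ and mass at most $\Lambda$ at $u$. Regard $h_\phi$ as a function of $(\xi_1,\xi_2)$, and let $S_\phi$ be the time-one map of its Hamiltonian flow $\dot\xi_\delta=\sum a_\gamma(u)\langle\delta,\gamma\rangle X_\gamma$. For each point of $M$ near $f^{-1}(u)$ we look for functions $\ti\xi_j=\xi_j+\upsilon_j$ of $\zeta$ with the following properties.
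\begin{enumerate}
\item[(R1)] The $\upsilon_j$ are holomorphic off the rays $e^{i\phi}\R_+$ with $h_\phi\neq0$. They have one-sided limits on these rays and limits at $0$ and $\infty$.
\item[(R2)] $\ti\xi^+=S_\phi(\ti\xi^-)$ along $e^{i\phi}\R_+$, where $+$ denotes the counterclockwise side.
\item[(R3)] $\overline{\upsilon_j(-1/\bar\zeta)}=-\upsilon_j(\zeta)$ and $\upsilon_2(0)=\tau\upsilon_1(0)$.
\end{enumerate}

Our aim is to show that this problem computes Yau's metric:

\begin{theorem}\label{main}
For every $u\in N^\circ$ and $\Lambda>0$ there is a neighborhood $U$ of $u$ such that, for all large $R$, the problem {\rm (R1)--(R3)} has a unique solution with $|\upsilon_j|\leq1$ on $f^{-1}(U)$. We have $d\ti\xi_1\wedge d\ti\xi_2=\varpi[\omega_{u,\Lambda}]$ for a K\"ahler form $\omega_{u,\Lambda}$, and for every $k\geq 0$
\begin{equation}\label{estimate}
\|\omega_R-\omega_{u,\Lambda}\|_{C^k(f^{-1}(U))}\leq C_k\,e^{-\Lambda R}.
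\end{equation}
Here the norm is taken with respect to a fixed metric, and $C_k$ does not depend on $R$.
\end{theorem}

Suppose that $u$ lies off the finitely many real curves near $u$ on which two of the relevant charges with $\langle\gamma,\gamma'\rangle\neq0$ have the same phase. Then the problem is equivalent to the integral equation
\begin{equation}\label{gmn}
\ti\xi_\delta(\zeta)=\xi_\delta(\zeta)+ic_\delta+\frac1{4\pi i}\sum_\gamma a_\gamma(u)\langle\delta,\gamma\rangle\int_{Z_\gamma(u)\R_+}\frac{d\zeta'}{\zeta'}\,\frac{\zeta'+\zeta}{\zeta'-\zeta}\;e^{\ti\xi_\gamma(\zeta')},
\end{equation}
where the real numbers $c_\delta$ are fixed by (R3). Up to conventions, this is the equation of Gaiotto-Moore-Neitzke \cite{GMN}. Finitely many iterations of \eqref{gmn} give $\omega_R$ to any prescribed exponential accuracy. The first iteration involves only the Bessel function $K_0$:

\begin{corollary}\label{one}
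Suppose that all charges with $a_\gamma(u)\neq0$ have mass at least $m>0$ at $u$, and let $\epsilon>0$. Then on a neighborhood of $f^{-1}(u)$, in every $C^k$ norm,
$$\omega_R=\SF-\frac1\pi\,\ddb\sum_{|Z_\gamma(u)|<2m}a_\gamma(u)K_0(R|Z_\gamma|)e^{i\theta_\gamma}+O(e^{-(2m-\epsilon)R}).$$
\end{corollary}

In particular, the exact exponential rate at which $\omega_R$ approaches $\SF$ along $f^{-1}(u)$ is the least mass of a charge with $a_\gamma(u)\neq0$.

Semi-flat metrics were introduced in \cite{GSVY}. Gross-Wilson \cite{GW} glued $\SF$ to the Ooguri-Vafa metric \cite{OV} and proved \eqref{estimate} with $\SF$ in place of $\omega_{u,\Lambda}$, for some small unspecified $\Lambda$; see \cite{CVZ} for other singular fibers. For torus fibrations of any dimension, semi-flat forms are the basis of the $C^k$ estimates in \cite{GTZ,HT}, and for general fibers there is an expansion in powers of the fiber size \cite{HT2}. None of these results identifies the exponentially small terms. That these terms should come from discs was proposed by Strominger-Yau-Zaslow \cite{SYZ} and developed by Fukaya \cite{Fu}. Kontsevich-Soibelman \cite{KS} showed that tropical discs reconstruct a K3 surface over a non-Archimedean field, and Lin \cite{Lin} related them to holomorphic discs. The formula for the metric was predicted in \cite{GMN}, and for compact K3 surfaces by Kachru-Tripathy-Zimet \cite{KTZ}. Fredrickson-Zimet \cite{FZ} constructed local models of Ooguri-Vafa type from it. To our knowledge, it has not been proved before for a compact manifold, even at the level of Corollary \ref{one}.

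Theorem \ref{main} establishes this prediction as an asymptotic expansion. We do not prove that the expansion converges as $\Lambda\to\infty$ for fixed $R$.

Here is an outline of the proof. We regard the jumps $S_\phi$ as a connection on the circle of phases. Any such connection deforms a given local solution of \eqref{ma} to a new one, without changing $\Omega$, and gauge equivalent connections give the same solution. Therefore a \emph{flat} connection on $N^\circ\times S^1$ yields local metrics that agree on overlaps. The main step is to find one which also makes sense at the singular fibers:

\begin{theorem}\label{flat}
There is a real flat connection $A$ of positive order on $N^\circ\times S^1$, with values in formal series in the $X_\gamma$, whose difference from the Ooguri-Vafa connection $A_b$ is regular near each critical value $b$.
\end{theorem}

The terms are defined in Section \ref{ss:series}. Positive order means that $X_\gamma$ occurs only where it is exponentially small, and regularity means that the coefficients extend holomorphically across the nodal fiber. The description of wall-crossing by a Maurer-Cartan equation goes back to \cite{Fu,CLM}, and the local model $xy=1+z$ behind regularity is taken from \cite{KS}.

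Section \ref{s:local} constructs the local metrics. Section \ref{s:flat} proves Theorem \ref{flat} and extracts the numbers $a_\gamma(u)$ from it. Section \ref{s:main} glues the local metrics and compares the result with $\omega_R$.

\section{Construction of the local metrics}\label{s:local}

All $C^k$ norms refer to fixed metrics on $M$ and $\PP^1$. An $R$-dependent tensor is \emph{tame} if each of its $C^k$ norms is bounded by a power of $R$. It is \emph{$\lambda$-small} if each of them is $O(e^{-\lambda'R})$ for every $\lambda'<\lambda$. If a K\"ahler form satisfying \eqref{ma} is tame, then so is its inverse. We always assume that $R$ is large, and we write $\zeta=|\zeta|e^{i\phi}$.

\subsection{The semi-flat form}\label{ss:sf}
Over a disc in $N^\circ$, the torus $T^2$ acts holomorphically on $M$ by translation by constant real combinations of the periods. We will use the following fact:
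\begin{equation}\label{star}
\text{a closed $(1,1)$-form $\eta$ that vanishes on the fibers is $T^2$-invariant.}
\end{equation}
To see this, write $\eta=a\,dw\wedge d\bar Z_1+a'\,dZ_1\wedge d\bar w+a''\,dZ_1\wedge d\bar Z_1$, where $w$ is a linear fiber coordinate. Since $d\eta=0$, the functions $a$ and $a'$ are constant on the fibers. For a generator $v$ of the action, $\iota_v\eta$ and $L_v\eta$ are then pulled back from the base. As $L_v\eta$ has average zero, it vanishes.

Choose a K\"ahler form $\omega_0$ with class in $\kappa+\R F$, and $\rho\in C^\infty(M^\circ)$ such that $\omega_0'=\omega_0+\ddb\rho$ is flat on the fibers. Comparing with the standard semi-flat form of any local section, we see from \eqref{star} that $\omega_0'$ is $T^2$-invariant. We take its local moment maps as the angle coordinates $\theta_1,\theta_2$. Then $\omega_0'-d\theta_1\wedge d\theta_2$ is pulled back from the base. The level sets of $(\theta_1,\theta_2)$ are $\omega_0'$-orthogonal to the fibers, so they are holomorphic sections; we call them \emph{leaves}. They depend only on $\kappa$. Thus $w=\theta_2-\tau\theta_1$ is a holomorphic fiber coordinate, and $\Omega=dZ_1\wedge dw$ for a suitable $Z_1$. Since $H^2(N^\circ,\R)=0$,
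\begin{equation}\label{class}
[\SF]=\kappa|_{M^\circ}.
\end{equation}

Now let $D$ be a small disc about a critical value $b$. Some holomorphic section over $D$ is a leaf. Indeed, pick any section and average $\omega_0$ under the corresponding inversion. By symmetry, the section is a leaf for the averaged form. This form is cohomologous to $\omega_0$ on $f^{-1}(D)$. The obstruction to their difference being $\ddb$-exact lies in $H^1(f^{-1}(D),\mathcal O)\cong\mathcal O(D)$, and translation by $w\mapsto w+\sigma$ changes it by a fixed nonzero multiple of $\sigma$. So it can be removed by a translation; compare \cite[Lemma 4.3]{GW}.

With such a leaf as origin, $f^{-1}(D)$ is a Tate curve. We may assume that $\theta_1$ is single-valued, that $Z_1,Z_2\to0$ at $b$, and that $2\pi i\tau=\log Z_1+g(Z_1)$ with $g$ holomorphic. Then $Z_1$ is a coordinate on $D$, and the monodromy is $(\theta_2,Z_2)\mapsto(\theta_2+\theta_1,Z_2+Z_1)$. We put $e=(\theta_1,Z_1)$.

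\subsection{Deformation of twistor lines}
Let $\omega$ be a K\"ahler form satisfying \eqref{ma} on an open set $W$. The form $\varpi=\varpi[\omega]$ has type $(2,0)$ for a complex structure $I_\zeta$, and $I_0$ is the given one \cite{HKLR}. For an $I_\zeta$-holomorphic function $h$, define $V_h\in T^{1,0}$ by $\iota_{V_h}\varpi=dh$, and put $\{h,h'\}=V_hh'$. For $\SF$ this gives
\begin{equation}\label{bracket}
\{X_\gamma,X_\delta\}=\langle\delta,\gamma\rangle X_{\gamma+\delta}.
\end{equation}
A function, form or map on $W\times\PP^1$ is \emph{real} if it is invariant under $\zeta\mapsto-1/\bar\zeta$, combined with complex conjugation in the case of functions and forms. A function on $W\times\PP^1$, or a $(0,1)$-form along $\PP^1$, is \emph{admissible} if it is smooth, real, $I_\zeta$-holomorphic for each $\zeta$, $c$-small for some $c>0$, and vanishes to infinite order at $\zeta=0,\infty$. In this subsection and the next, $\db$ acts on $\zeta$.

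\begin{lemma}\label{twistor}
Let $\omega$ be tame, let $H$ be an admissible $(0,1)$-form, and let $W'\Subset W$.

{\rm (a)} There is a unique real map $\Phi:W'\times\PP^1\to W$, exponentially close to the projection, with $\Phi(\cdot,0)={\rm id}$ and
\begin{equation}\label{line}
\iota_{\db\Phi}\varpi=dH\quad\text{along }\Phi.
\end{equation}
Any map with the same properties that solves \eqref{line} up to a $\lambda$-small error differs from $\Phi$ by a $\lambda$-small amount.

{\rm (b)} For fixed $\zeta$ we have $\Phi^*\varpi=\varpi[\omega_H]$, where $\omega_H$ is a tame K\"ahler form satisfying \eqref{ma}. Moreover, $\omega_H=\omega+d\mu_H$ with $\mu_H=\frac{iR}2\iota_{\de_\zeta\Phi}\Omega|_{\zeta=0}$.

{\rm (c)} Let $H_\sigma$ and $G_\sigma$, $\sigma\in[0,1]$, be uniformly admissible families of $(0,1)$-forms and of functions. If $\de_\sigma H-\db G-\{H,G\}$ is $\lambda$-small, then so are $\omega_{H_1}-\omega_{H_0}$ and $\mu_{H_1}-\mu_{H_0}$.
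\end{lemma}

\begin{proof}
(a) Write $\Phi(p,\zeta)=\exp_pv(\zeta)$ using the fixed metric. After multiplication by $\zeta$ near $0$ and by $\zeta^{-1}$ near $\infty$, \eqref{line} is a smooth first order equation for $v:\PP^1\to T_pM$. For $H=0$, its linearization at $v=0$ is the $\db$-operator of the bundle $(T_pM,I_\zeta)\cong\mathcal O(1)^{\oplus2}$. This operator is onto, and its real kernel consists of the constant maps. Hence it is invertible on real sections that vanish at $0$. Up to a tame change of frame it does not depend on $p$ or $R$, so its inverse is bounded by a power of $R$ in H\"older norms. The nonlinear terms are tame and $H$ is $c$-small. The contraction principle in a ball of radius $e^{-cR/2}$ now gives existence, uniqueness and the last assertion. Derivatives in $p$ and $\zeta$ are estimated by differentiating the equation.

(b) Since $\varpi$ is closed and depends holomorphically on $\zeta$, we have $\db(\Phi^*\varpi)=d\Phi^*dH=0$. Also, $\zeta\Phi^*\varpi\to-\frac{iR}2\Omega$ as $\zeta\to0$. By reality and Liouville's theorem, $\Phi^*\varpi=\varpi[\omega_H]$ for a closed real form $\omega_H$. The identity $(\Phi^*\varpi)^2=0$ says that $\omega_H$ has type $(1,1)$ and satisfies \eqref{ma}. Differentiating $\zeta\Phi^*\varpi$ at $\zeta=0$ gives the formula for $\mu_H$. Thus $\omega_H$ is exponentially close to $\omega$, and so it is positive.

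(c) Let $\Phi_0$ be the solution for $H_0$, and let $\Phi_\sigma$ be its image under the flow of $V_{G_\sigma}$. This flow preserves $\varpi$ and is the identity to infinite order at $\zeta=0$. Hence $\Phi_\sigma^*\varpi$ and $\de_\zeta\Phi_\sigma|_{\zeta=0}$ do not depend on $\sigma$. For a local function $h$ which is $I_\zeta$-holomorphic for each $\zeta$, put $\mathcal E(h)=\db(h\circ\Phi_\sigma)-(\db h+\{H_\sigma,h\})\circ\Phi_\sigma$. This is the error in \eqref{line}, viewed as a vector field and applied to $h$. By the Jacobi identity,
$$\de_\sigma\mathcal E(h)=\mathcal E(\{G,h\})+\{\db G+\{H,G\}-\de_\sigma H,h\}\circ\Phi_\sigma.$$
This linear ODE shows that the error is $\lambda$-small, and (a) applies.
\end{proof}

\subsection{The Riemann-Hilbert problem}
We apply this to $\SF$. Observe that
\begin{equation}\label{size}
|X_\gamma|=\exp\big({-\tfrac R2}(|\zeta|+|\zeta|^{-1})\ord_\gamma\big),\qquad\ord_\gamma(u,\phi)=\Re(e^{-i\phi}Z_\gamma(u)).
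\end{equation}
Hence, if $\ord_\gamma(u,\cdot)>\lambda>0$ on the support of a function $\alpha(\phi)$, then $\alpha X_\gamma$ is $\lambda$-small near $f^{-1}(u)$ and vanishes to infinite order at $\zeta=0,\infty$.

Let $\phi_j$ be finitely many phases. Let $h_j=\sum a_\gamma X_\gamma$ be a finite sum over charges of phase $\phi_j$ at $u$, with $a_\gamma=a_{-\gamma}\in\R$. We also allow $h_j=L(X_\gamma)$, where $L(z)=\sum_{k\geq1}(-1)^{k-1}z^k/k^2$. Let $\chi_j(\phi)$ increase from $0$ to $1$ on an arc about $\phi_j$. We take these arcs to be disjoint, within $\pi/4$ of $\phi_j$, and symmetric under $\phi\mapsto\phi+\pi$.

\begin{lemma}\label{rh}
Near $f^{-1}(u)$, the problem {\rm (R1)--(R3)} for the $h_j$ has a unique solution with $|\upsilon|\leq1$. It satisfies $d\ti\xi_1\wedge d\ti\xi_2=\varpi[\omega_H]$, where $H=\sum h_j\db\chi_j$.
\end{lemma}

\begin{proof}
Let $\Phi$ solve \eqref{line}. On the $j$-th arc, compose $\Phi$ with the flow of $V_{h_j}$, for time $-\chi_j$ on the clockwise side of $\phi_j$ and for time $1-\chi_j$ on the other side. The resulting map $\ti\Phi$ solves \eqref{line} with right-hand side zero off the rays, and $\ti\Phi^*\varpi=\Phi^*\varpi$. So $\ti\xi=\xi\circ\ti\Phi$ is holomorphic in $\zeta$ and satisfies (R2). As $\ti\Phi={\rm id}+O(\zeta)$, the functions $\upsilon_j$ are bounded, and they are exponentially small. Their limits at $0$ are $-\frac R2\de_\zeta(Z_j\circ\Phi)|_{\zeta=0}$, because $\Phi$ solves the homogeneous equation to infinite order there. This gives (R3).

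The difference of two solutions has additive jumps bounded by $e^{-cR(|\zeta|+|\zeta|^{-1})}$ times its supremum. By (R2) these jumps extend holomorphically to sectors, so in the Cauchy formula we can keep the contours at a fixed angle from $\zeta$. The only constant that satisfies (R3) is zero. Hence the supremum is at most half of itself.
\end{proof}

\subsection{The Ooguri-Vafa metric}\label{ss:ov}
Let $D$ be a disc about a critical value $b$, so small that $\Im\tau$ is large. The calculation that follows is essentially that of \cite[Section 4]{GMN}.

\begin{proposition}\label{ov}
There is a tame K\"ahler form $\OV$ on $f^{-1}(D)$ satisfying \eqref{ma}, and there are $I_\zeta$-holomorphic functions $x,y,z$ with $xy=1+z$, locally holomorphic in $\zeta\in\C^*$, with the following properties.

{\rm (a)} Over $D\setminus\{b\}$ we have $\varpi[\OV]=d\ti\xi_1\wedge d\ti\xi_2$, where $\ti\xi$ solves {\rm (R1)--(R3)} for the Hamiltonians $L(X_{\pm e})$ on the rays $\pm Z_1\R_+$. Moreover, $z=e^{\ti\xi_1}$, and $x=e^{\ti\xi_2}$ where $\Im(Z_1/\zeta)>0$.

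{\rm (b)} Given $\epsilon>0$, over a sufficiently small disc about $b$ the functions $x,y,z^{\pm1}$ and each of their derivatives are $O(e^{\epsilon R(|\zeta|+|\zeta|^{-1})})$, for $\phi$ in any bounded interval.
\end{proposition}

\begin{proof}
Take new angle variables $t_1,t_2$, with the same monodromy as $\theta_1,\theta_2$. Define $\ti\xi_1$ as $\xi_1$ with $t_1$ in place of $\theta_1$, and put $z=e^{\ti\xi_1}$. Define $\ti\xi_2$ as $\xi_2$ with $t_2$ in place of $\theta_2$, plus
$$\upsilon(\zeta)=-\frac1{4\pi i}\sum_\pm\pm\int_{\pm Z_1\R_+}\frac{d\zeta'}{\zeta'}\,\frac{\zeta'+\zeta}{\zeta'-\zeta}\log(1+z(\zeta')^{\pm1}).$$
These functions have the required jumps and reality. We have
$$\upsilon(0)=\frac1\pi\sum_{k\geq1}\frac{(-1)^k}kK_0(kR|Z_1|)\sin kt_1.$$
We map to $M$ by $w=t_2-\tau t_1-i\upsilon(0)$; this is the second condition in (R3). Then $-\Im w=\int_0^{t_1}V\,dt_1$, where
$$V=\Im\tau+\frac1\pi\sum_{k\geq1}(-1)^kK_0(kR|Z_1|)\cos kt_1.$$
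By Poisson summation, $V$ is harmonic in $(t_1,RZ_1)\in\R/2\pi\Z\times\C$. Let $\varrho$ be the distance to the point $(\pi,0)$. Where $R|Z_1|\leq1$, the function $V-1/(2\varrho)-\frac1{2\pi}\log R$ is bounded, with bounded derivatives near $(\pi,0)$. Where $R|Z_1|\geq1$, the function $V-\Im\tau$ is bounded. So $V\geq1$, and our map is a diffeomorphism onto $f^{-1}(D\setminus\{b\})$.

The form $d\ti\xi_1\wedge d\ti\xi_2$ has no jumps, and has a simple pole at $\zeta=0$ with residue $-\frac{iR}2dZ_1\wedge dw$. As in Lemma \ref{twistor}(b), it equals $\varpi[\OV]$ for a closed real $(1,1)$-form $\OV$ satisfying \eqref{ma}. Contracting with $\de/\de t_2$ shows that $t_1$ is the moment map of the circle action. This forces
$$\OV=2iV\de t_1\wedge\db t_1+\tfrac12R^2V\,i\,dZ_1\wedge d\bar Z_1,$$
which is the Gibbons-Hawking metric with potential $V$. It extends smoothly over the nodal fiber \cite[Section 3]{GW}.

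To check tameness, put $s=e^{-iw}$, and take $|t_1|\leq\pi$. Where $\varrho\geq\frac12$, the metric and $s^{\pm1}$ are tame in the coordinates $(Z_1,t_1,\Re w)$, because $\int_0^{t_1}V=O(\log R)$. Near the node, holomorphic coordinates on $M$ are $z_1=s$ and $z_2=e^{2\pi i\tau}/s$, with $0<t_1<2\pi$. Put $P=\int_\pi^{t_1}(V-\frac1{2\varrho})\,dt_1=O(\log R)$, and define $v_1,v_2$ by
$$z_1=R^{-1/2}e^{g/2-P}v_1,\qquad z_2=R^{-1/2}e^{g/2+P}v_2.$$
Then $v_1v_2=RZ_1$ and $|v_2|^2-|v_1|^2=2(t_1-\pi)$. These are the standard coordinates at a Gibbons-Hawking pole, and in them the metric and $P$ are tame. In both regions the map to $M$ is therefore tame. Its Jacobian is bounded below by a power of $R$ by \eqref{ma}, so its inverse is tame as well.

Now fix $\zeta$, and put $x=e^{\ti\xi_2}$ where $\Im(Z_1/\zeta)>0$. Continuation across $Z_1/\zeta\in\R_+$ gives $e^{\ti\xi_2}(1+z)$. Continuation across $Z_1/\zeta\in\R_-$ gives $e^{\ti\xi_2}(1+z^{-1})$, on a branch of $e^{\ti\xi_2}$ that differs from the previous one by the factor $z$. The two results agree. So $x$ and $y=(1+z)/x$ are holomorphic off the nodal fiber. The smooth part of this fiber is totally real for $I_\zeta$, since $\varpi$ restricts to $-\OV$ on it. By Hartogs' theorem, totally real surfaces and points in a complex surface are removable, so $x$ and $y$ extend.

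Over a fixed small circle about $b$, the function $\upsilon$ is exponentially small and $Z_1,Z_2$ are small. So the bound in (b) holds there, and it holds inside by the maximum principle. The functions $x,y,z^{\pm1}$ are harmonic for a tame metric and holomorphic in $\zeta$, so their derivatives satisfy the same bound after a small change of $\epsilon$.
\end{proof}

\section{Construction of the wall-crossing data}\label{s:flat}

In this section the $X_\gamma$ are formal symbols, and $R$ plays no role.

\subsection{Series and connections}\label{ss:series}
A \emph{series} on $N^\circ\times S^1$ is locally an expression $\sum\alpha_\gamma X_\gamma$, where the $\alpha_\gamma$ are real differential forms and $\gamma$ runs over the nonconstant charges. We require that, on a compact set and for each $\lambda$, only finitely many of the sets $\supp\alpha_\gamma$ meet $\{\ord_\gamma\leq\lambda\}$. The \emph{order} of the series at a point is the least value of $\ord_\gamma$ among those $\gamma$ for which the point lies in $\supp\alpha_\gamma$. The bracket \eqref{bracket} makes series into a graded Lie algebra, and the order of a bracket is at least the sum of the orders. A series is \emph{real} if it is invariant under $(\phi,\gamma)\mapsto(\phi+\pi,-\gamma)$. All constructions below respect this symmetry.

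A \emph{connection} is a series $A$ of degree one. Its curvature is $dA+\frac12\{A,A\}$. A \emph{gauge transformation} is a composition of flows $\de_\sigma A=dG+\{A,G\}$, where $G$ has degree zero and positive order.

Near a critical value $b$, write $D=\{|Z_1|<3r\}$, $z=X_e$, $e^{-i\phi}Z_1=p+iq$ and $\beta=\phi-\arg Z_1$. Let $\chi$ increase from $0$ to $1$ inside $(-\frac\pi4,\frac\pi4)$. The \emph{Ooguri-Vafa connection} on $(D\setminus\{b\})\times S^1$ is
$$A_b=d\chi(\beta)\,L(z)+d\chi(\beta-\pi)\,L(z^{-1}).$$
It is flat and has order at least $|Z_1|/\sqrt2$. Let $X_2$ be the symbol of $(\theta_2,Z_2)$. Then
$$x=X_2(1+z)^{\chi(\beta)},\qquad y=X_2^{-1}(1+z)^{1-\chi(\beta)}\qquad(|\beta|<\tfrac{3\pi}4)$$
are parallel for $\nabla_b=d+\{A_b,\cdot\}$. As in Proposition \ref{ov}, for fixed $\phi$ they extend to single-valued parallel series on $D\setminus\{b\}$, and $xy=1+z$. Their orders extend continuously to $b$, with value $0$. Since $dZ_2=\tau\,dZ_1$, along the lines $p={\rm const}$ we have
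\begin{equation}\label{mono}
\de_q\ord x=-\Im\tau\leq-1,\qquad\de_q\ord y=\Im\tau\geq1.
\end{equation}

The \emph{weight} of $X_\gamma$ is $\langle e,\gamma\rangle$. The \emph{regular monomials} are
$$X_\delta z^kx^m,\quad X_\delta z^ky^m\quad(m>0,\ k\in\Z),\qquad X_\delta z^k\quad(k\neq0),$$
where $\delta$ is a constant charge. They have weights $m$, $-m$ and $0$. A series is \emph{regular} if on $\{|Z_1|<r\}\times S^1$ it is a series in regular monomials, with coefficients that are smooth across $b$ and satisfy the finiteness condition there too. Its order can be computed from either expansion, because on a dense open set $x$ and $y$ are monomials times invertible series of order zero. The ring $\R[x,y,z^{\pm1}]/(xy-1-z)$ is closed under the bracket, so regular series form a Lie subalgebra. On it, $\nabla_b$ acts by differentiating the coefficients.

\subsection{Proof of Theorem \ref{flat}}
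We use the same $r$ for all $b$. Let $\rho_b$ be a cutoff function supported in $D$ and equal to $1$ for $|Z_1|\leq2r$. Consider connections $A=\sum_b\rho_bA_b+a$, where $a$ is regular and has order at least $r$. Their curvature $\mathcal F$ is regular. For $a=0$ we have $\mathcal F=\sum d\rho_b\wedge A_b$, which has order at least $r$. It suffices to find $\eta>0$ with the following property.
\begin{quote}
If $\mathcal F$ has order at least $\lambda\geq r$, then we can change $a$ by a regular series of order at least $\lambda$ so that the new curvature has order at least $\lambda+\eta$.
\end{quote}
The sum of all these changes is then a series, and it makes $A$ flat.

Cover $N$ by the discs $\{|Z_1|<2r\}$ and by finitely many discs that avoid all the sets $\{|Z_1|\leq r\}$. Choose a cutoff function $\psi$ in each disc, and $\epsilon>0$, so that every $\epsilon$-ball in $N$ lies in one of the sets $\{\psi=1\}$. Put $d_0=\nabla_b$ on a disc of the first kind and $d_0=d$ on a disc of the second kind. In both cases $d+\{A,\cdot\}=d_0+\{a',\cdot\}$, where $a'$ has order at least $r/2$.

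On each disc we will define operators $\mathcal K$ and $\mathcal P$ on regular series. For a $d_0$-parallel monomial $E$ we choose a vector field $v$ tangent to $N$, with flow ${\rm Fl}_t$, and put
\begin{equation}\label{homotopy}
\mathcal K(\alpha E)=\Big(\int_0^1\iota_v{\rm Fl}_{-t}^*\alpha\,dt\Big)E,\qquad\mathcal P(\alpha E)=({\rm Fl}_{-1}^*\alpha)E.
\end{equation}
By Cartan's formula, $1-\mathcal P=d_0\mathcal K+\mathcal Kd_0$. These operators move supports forward along $v$. We choose $v$ as $\psi$ times a field of unit length along which the order of $E$ increases at a rate of at least $c_0$, where $c_0>0$ does not depend on $E$.

On a disc of the second kind, take $E=X_\gamma$ and the direction of the gradient of $\ord_\gamma$. The rate is $|dZ_\gamma|$, which is bounded below because $\gamma$ is nonconstant.

On a disc of the first kind, take the direction $\pm\de_p$ for $E=X_\delta z^k$, according to the sign of $k$. Take $-\de_q$ for all series of positive weight and $\de_q$ for all series of negative weight. The rate is bounded below by \eqref{mono}. We must check that \eqref{homotopy} makes sense, say in weight $m>0$. Let $\ell$ be the half-line $\{p=0,\ q\leq-r\}$. Off $\ell$, a regular series of weight $m$ is a series in the monomials $X_\delta z^kx^m$. This holds by definition where $|Z_1|<r$, it holds where $p=0<q$ because $x=X_2$ there, and it holds where $p\neq0$ because $1+z$ is invertible there. The half-line $\ell$ lies in the sector $|\beta-\frac\pi2|<\frac\pi4$. This sector is invariant under the forward flow, and in it $A_b=0$, so that the $X_\gamma$ are parallel. We can therefore split a series by a partition of unity and apply \eqref{homotopy} to each part in its own frame. The result does not depend on the splitting: away from the line $p=0$, it is given by $\nabla_b$-parallel transport along the flow. It is regular, because no trajectory leads from $\ell$ into $\{|Z_1|<r\}$.

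Now replace $a$ by $a-\mathcal K\mathcal F$. The Bianchi identity reads $d_0\mathcal F=-\{a',\mathcal F\}$, so the new curvature is
$$\mathcal P\mathcal F-\mathcal K\{a',\mathcal F\}-\{a',\mathcal K\mathcal F\}+\tfrac12\{\mathcal K\mathcal F,\mathcal K\mathcal F\}.$$
The last three terms have order at least $\lambda+r/2$. We do this for each of the discs in turn. Up to terms of order at least $\lambda+r/2$, the final curvature is $\mathcal P_n\cdots\mathcal P_1\mathcal F$. A term of this series at a point $u$ comes from a term of $\mathcal F$ along a broken trajectory ending at $u$. If this trajectory had length less than $\epsilon$, it would stay in one of the sets $\{\psi=1\}$, and the corresponding step alone would have length $1$. So its length is at least $\min(\epsilon,1)$. We can thus take $\eta=\min(r/2,c_0\epsilon,c_0)$. This completes the proof of Theorem \ref{flat}.

\subsection{Normal form on a circle}
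The next lemma is a formal version of the normal form for Stokes cocycles \cite{BV}. A connection on $\{u\}\times S^1$ is \emph{normal} if it has the form $\sum h_j\,d\chi_j$, with finite sums $h_j=\sum a_\gamma X_\gamma$ as in Lemma \ref{rh}. Changing the $\chi_j$ does not change its gauge class.

\begin{lemma}\label{normal}
Modulo terms of order greater than $\Lambda$, every connection of positive order on $\{u\}\times S^1$ is gauge equivalent to a normal one, whose arcs may be taken arbitrarily short. The coefficients $a_\gamma$ of mass less than $\Lambda$ depend only on the gauge class modulo such terms.
\end{lemma}

\begin{proof}
Let $c>0$ be a lower bound for the order. Only finitely many charges occur in order at most $\Lambda$, and only sums of at most $2\Lambda/c$ of them will matter. Choose the $\chi_j$ for the phases of all these sums, with very short arcs.

Suppose that the connection is normal up to a remainder of order at least $\lambda$. For a term $\alpha X_\gamma$ of the remainder, of phase $\phi_j$, write $\alpha-(\int\alpha)\,d\chi_j=dG_\gamma$, with $G_\gamma$ supported in the half circle $\{\ord_\gamma>0\}$. On this half circle $\ord_\gamma$ increases towards $\phi_j$. So $G=\sum G_\gamma X_\gamma$ has order at least $\lambda$, up to a loss that is as small as we like. The gauge transformation generated by $-G$ makes the connection normal up to order $\lambda+c/2$. Finitely many such steps prove existence.

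Suppose that two normal connections, which we may write with the same very short arcs, are related by $\exp G$, and that $G$ has order exactly $\lambda<\Lambda$. Then $dG_\gamma=(a'_\gamma-a_\gamma)\,d\chi_j$ wherever $\ord_\gamma<\min(\lambda+c,\Lambda)$. Since $G_\gamma$ vanishes at both ends of its half circle, it vanishes wherever $\ord_\gamma$ is close to $\lambda$. This is a contradiction. So $G$ has order at least $\Lambda$, and $a'_\gamma=a_\gamma$ below mass $\Lambda$.
\end{proof}

\subsection{Counting tropical discs}
Consider families of real numbers $a_\gamma(u)=a_{-\gamma}(u)$, where $u\in N^\circ$, $\gamma$ is nonconstant and $Z_\gamma(u)\neq0$. Call $\gamma$ \emph{active} at $u$ if $a_\gamma(u)\neq0$. Let $S_\phi(u)$ be the formal time-one map of $\sum a_\gamma(u)X_\gamma$, summed over all charges of phase $\phi$. We impose three conditions for every $\Lambda$.
\begin{enumerate}
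\item[(W1)] Locally on $N^\circ$, only finitely many charges are active with mass at most $\Lambda$, and their masses are bounded away from zero.
\item[(W2)] Let $J$ be an arc shorter than $\pi/2$ whose endpoints are not phases of such charges at $u$. For $u'$ near $u$, the composition of the $S_\phi(u')$, $\phi\in J$, in counterclockwise order is independent of $u'$, modulo the $X_\gamma$ with $|Z_\gamma(u)|>\Lambda$.
\item[(W3)] For each critical value $b$ there is a finite set of exceptional phases with the following property. Given a compact set of nonexceptional phases, for $u$ close to $b$ the numbers $a_\gamma(u)$ with phase in this set and mass at most $\Lambda$ are $(-1)^{k-1}/k^2$ if $\gamma=ke$, and zero otherwise.
\end{enumerate}
Condition (W2) is the wall-crossing formula of \cite{KS2}. Condition (W3) says that, at a generic phase, only the two initial rays come near a singular fiber.

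\begin{proposition}\label{bps}
There is exactly one family that satisfies {\rm (W1)--(W3)}. It is given by the normal forms of the restrictions of $A$ to the circles $\{u\}\times S^1$.
\end{proposition}

\begin{proof}
Define $a_\gamma(u)$ by Lemma \ref{normal}, letting $\Lambda\to\infty$. For $u'$ near $u$, flatness shows that the restrictions of $A$ to the two circles are gauge equivalent. The finitely many terms that bring $A$ to normal form at $u$, modulo order greater than $\Lambda+1$, still have positive order at $u'$. So we obtain a normal form at $u'$ by factoring each $S_\phi(u)$ into an ordered product, according to the phases at $u'$. This proves (W1) and (W2).

The proof of Lemma \ref{normal} also applies to $a|_{\{b\}\times S^1}$, in the Lie algebra of regular monomials, where $X_\delta z^kx^m$ has phase $\arg Z_\delta$. It produces a normal form $\sum h_j\,d\chi_j$, and we declare its phases $\phi_j$ to be exceptional. For $u$ near $b$, flatness shows that $A$ is gauge equivalent on $\{u\}\times S^1$ to $A_b+\sum h_j\,d\chi_j$. By a further gauge transformation we make the arcs of $A_b$ very short. As $Z_1,Z_2\to0$ at $b$, all charges that then occur in a small sector about $\phi_j$ have their phases in this sector. Passing to the normal form in each sector separately gives (W3).

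For uniqueness, fix $\Lambda$ and a phase $\phi$ that is nonexceptional for two given families. Suppose that they differ for some charge of phase $\phi$ and mass less than $\Lambda$, and let $\lambda$ be the infimum of such masses. By (W1) and (W3), there are $u\in N^\circ$ and a charge $\gamma$, of phase $\phi$ and mass $\lambda>0$ at $u$, for which the families differ at points arbitrarily close to $u$. By (W2), $a_\gamma(u')-a_\gamma(u)$ is a universal rational polynomial in the $a_\delta(u)$ of phase $\phi$ and smaller mass. So the discrepancy at $\gamma$ is a nonzero constant near $u$. But the mass of $\gamma$ is strictly monotone along the curve $\arg Z_\gamma=\phi$, which contradicts the choice of $\lambda$. The exceptional phases are recovered from (W2) by moving $u$ slightly.
\end{proof}

\begin{rk}
The last paragraph is also an algorithm. We follow the curve $\arg Z_\gamma=\phi$ in the direction of decreasing mass, split $\gamma$ whenever (W2) requires it, and stop at the critical values. The resulting finite trees are the tropical discs of \cite{KS,Lin}, and $a_\gamma(u)$ is a sum of rational weights over them.
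\end{rk}

\section{Main estimates}\label{s:main}

Fix $\lambda>0$, and let $A$ be as in Theorem \ref{flat}. From now on, the $X_\gamma$ are again functions.

\subsection{Comparison of the local metrics}

\begin{proposition}\label{overlap}
Every $s\in N$ has a neighborhood $U_s$ and a tame K\"ahler form $\omega_s$ on $f^{-1}(U_s)$, satisfying \eqref{ma}, such that $\omega_{s'}-\omega_s$ is $\lambda$-small near $f^{-1}(s')$ for all $s'\in U_s\cap N^\circ$. If $s\in N^\circ$, then $\omega_s=\SF+d\mu_s$, and $\mu_{s'}-\mu_s$ is $\lambda$-small near $f^{-1}(s')$ as well.
\end{proposition}

\begin{proof}
Let $s\in N^\circ$. Near $\{s\}\times S^1$, discard all but finitely many terms of $A$, so that the discarded terms have order greater than $\lambda+1$. The curvature of what remains is a finite sum of order greater than $\lambda+1$. For $s'$ near $s$, let $H_{s'}$ be the $(0,1)$-part of the restriction of this truncated connection to $\{s'\}\times S^1$, viewed as a $1$-form in $\zeta$. Thus the coefficients are frozen at $s'$, while the $X_\gamma$ are functions on $M$. By \eqref{size}, if $U_s$ is a small enough disc, then $H_{s'}$ is admissible over a neighborhood of $\bar U_s$ for all $s'\in U_s$. Let $\omega_s$ and $\mu_s$ be obtained from $\SF$ and $H_s$ by Lemma \ref{twistor}.

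Join $s$ to $s'$ by a path in $U_s$ with parameter $\sigma$, and let $G$ be the $d\sigma$-component of the truncated connection. Then $\de_\sigma H-\db G-\{H,G\}$ is a component of the curvature, so it is $\lambda$-small. Lemma \ref{twistor}(c) now gives the claim. The same lemma, with $G=0$, shows that the choice of truncation is irrelevant.

Next let $s=b$ be a critical value, so that $A=A_b+a$ near $b$. We truncate the regular series $a$ in the same way, and substitute the functions $x,y,z$ of Proposition \ref{ov}. By part (b) of that proposition, for $s'$ in a small disc $U_b$ we obtain forms $H'_{s'}$ that are admissible for $\OV$. Let $\omega_b$ be obtained from $\OV$ and $H'_b$. As before, $\omega_b$ differs by a $\lambda$-small amount from the metric obtained from $\OV$ and $H'_{s'}$.

It remains to compare this last metric with $\omega_{s'}$ when $s'\neq b$. Let $\Phi'$ be its solution of \eqref{line}. Near $f^{-1}(s')$, let $\Psi$ be the solution for $\SF$ and the $(0,1)$-part of $A_b|_{\{s'\}\times S^1}$. By Proposition \ref{ov}(a) and the uniqueness in Lemma \ref{rh}, we have $\Psi^*\varpi[\SF]=\varpi[\OV]$. The proof of that lemma also shows that $\Psi$ pulls back the parallel series $x,y,z$ of Section \ref{ss:series} to the functions with the same names. By the chain rule, $\Psi\circ\Phi'$ solves \eqref{line} for $\SF$ and the connection $A_b+a$, with $a$ truncated. Since $(\Psi\circ\Phi')^*\varpi[\SF]=\Phi'^*\varpi[\OV]$, the claim follows.
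\end{proof}

\subsection{Comparison with the Ricci-flat metric}
Choose finitely many relatively compact subsets of the $U_s$ that cover $N$, and patch the corresponding $\omega_s$ by a partition of unity on $N$. This gives a tame positive $(1,1)$-form $\ti\omega$ on $M$. By Proposition \ref{overlap} and compactness, the $\omega_s$ agree on overlaps up to $\lambda$-small errors. Hence $d\ti\omega$ is $\lambda$-small, and $\ti\omega$ solves \eqref{ma} up to a $\lambda$-small error. Patching the $\mu_s$ in the same way, we see that on any fixed compact subset of $M^\circ$
\begin{equation}\label{exact}
\ti\omega=\SF+(\text{exact})+(\lambda\text{-small}).
\end{equation}

Let $\mathcal G$ be the Green operator of the Dolbeault Laplacian of a fixed K\"ahler metric on $M$. The projections $1-\de^*\mathcal G\de$ and $1-\db^*\mathcal G\db$ commute by the K\"ahler identities. Applying both to $\ti\omega$, we obtain a closed real $(1,1)$-form $\hat\omega$ such that $\hat\omega-\ti\omega$ is $\lambda$-small.

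The singular fibers are irreducible, so every class in $H_2(M,\R)$ orthogonal to $F$ is represented by a cycle in $M^\circ$. By \eqref{class} and \eqref{exact}, the class $[\hat\omega]$ lies within a $\lambda$-small distance of the line $\kappa+\R F$. Along this line the volume is an affine function with slope $8\pi^2$. The volumes of $\hat\omega$ and $\omega_R$ agree up to a $\lambda$-small error, and hence so do their classes. After adding a $\lambda$-small harmonic form, we may assume that $[\hat\omega]=[\omega_R]$.

Since $\hat\omega$ and its inverse are tame, the Poincar\'e and Schauder constants of its Laplacian are bounded by powers of $R$. The contraction principle and elliptic regularity therefore give a $\lambda$-small function $\psi$ such that $\hat\omega+\ddb\psi$ solves \eqref{ma}. By uniqueness, this solution is $\omega_R$. We conclude that
\begin{equation}\label{global}
\omega_R-\omega_s\ \text{ is $\lambda$-small near $f^{-1}(s)$, for every $s\in N$}.
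\end{equation}

\subsection{The instanton expansion}
Given $u\in N^\circ$ and $\Lambda$, take $\lambda=\Lambda+1$. By Lemma \ref{normal} and Proposition \ref{bps}, modulo order greater than $\Lambda+2$ the restriction of $A$ to $\{u\}\times S^1$ is gauge equivalent to the normal connection with coefficients $a_\gamma(u)$. The equivalence consists of finitely many flows, each of which can be truncated to a finite sum. By Lemma \ref{twistor}(c), the two connections give the same metric near $f^{-1}(u)$, up to a $\lambda$-small error.

By (W1), there is an $\epsilon\in(0,\frac12)$ such that no active charge at $u$ has mass in $(\Lambda,\Lambda+2\epsilon]$. If the arcs and $U$ are small, then removing the charges of mass greater than $\Lambda$ changes $H$, and hence the metric, by a $(\Lambda+\epsilon)$-small amount. By Lemma \ref{rh}, the metric that remains is $\omega_{u,\Lambda}$. Together with \eqref{global}, this completes the proof of Theorem \ref{main}.

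\begin{proof}[Proof of Corollary \ref{one}]
Take $\Lambda=2m$. Terms of degree two or more in the $X_\gamma$ are $O(e^{-(2m-\epsilon)R})$, so it suffices to solve (R1)--(R3) to first order in the $a_\gamma$. The first order solution is \eqref{gmn} with $X_\gamma$ in place of $e^{\ti\xi_\gamma}$. At $\zeta=0$ the integral equals $2K_0(R|Z_\gamma|)e^{i\theta_\gamma}$. Solving $\upsilon_2(0)=\tau\upsilon_1(0)$ for $c_1$ and $c_2$, we find that
$$\upsilon_1(0)=\de_w\psi,\qquad\psi=-\frac1\pi\sum a_\gamma(u)K_0(R|Z_\gamma|)e^{i\theta_\gamma}.$$
On a fiber, the first order change of the K\"ahler form is $-i\,d\upsilon_1(0)\wedge dw=\ddb\psi$. So on $f^{-1}(U)$ the first order change differs from $\ddb\psi$ by a closed $(1,1)$-form that vanishes on the fibers. This form is $T^2$-invariant by \eqref{star}. It contains only nonzero Fourier modes, so it is zero.
\end{proof}

\begin{rk}
Estimate \eqref{global} includes the singular fibers. There it describes $\omega_R$ to all exponential orders as a deformation of the Ooguri-Vafa metric by polynomials in $x$, $y$ and $z^{\pm1}$.
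\end{rk}

\end{document}
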